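# On the correlation length of two-dimensional liquid crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations suggest that the two-dimensional (2D) Lebwohl-Lasher (LL) model has no critical low temperature phase, but only a crossover towards order at zero temperature. We prove this for the nematic correlations at low temperature, and we determine the crossover scale. The correlations decay exponentially, with correlation length $\xi=\exp[(6\pi+o(1))J/T]$. We also obtain the logarithmic decay of the stiffness and the size dependence of the order parameter. The 2D Heisenberg model is treated with the same tools, and it has the same exponential rate in units of the bare stiffness.

## I. Introduction

At low temperature the molecules of a liquid crystal film are locally parallel. The Mermin-Wagner theorem forbids long range order, and what replaces it depends on the symmetry. The 2D XY-model, with Abelian symmetry, has a phase with quasi-long-range order (QLRO). For the 2D Heisenberg model, Polyakov [1] predicted a finite correlation length, with $\ln\xi\simeq2\pi J/T$.

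The LL-model [2] has the symmetry of the Heisenberg model, but has stable point defects like the XY-model. Kunz and Zumbach [3] argued for a topological transition. Fariñas-Sánchez, Botet, Berche and Paredes [4] found numerically that hyperscaling fails and that the stiffness decreases logarithmically with the size. They concluded that a crossover is more plausible. Scattering theory [5] and tensor networks [6] also speak against QLRO.

The crossover scale has remained controversial. Caracciolo *et al.* [7] measured a correlation length about $10^7$ times smaller than the perturbative prediction. References [7,8] favour a low temperature behaviour different from that of the Heisenberg model, while [9,10] argue for the same one.

Rigorous results came in 2026. Exponential decay was proved for the $O(n)$ models with $n\ge3$ [11,12]. The mass asymptotics of the $O(4)$ model and a massive continuum limit of the $O(3)$ model were obtained in [13]. For the LL-model, the best result we know is Oshikawa's bound $C\exp[-c\ln^2(2+|x|)]$, valid at every temperature [14]. It leaves open whether $\xi$ is finite at low temperature.

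The goal of this work is to prove, for the LL-model, that

$$\lim_{T\to0}\ \frac TJ\ln\xi=6\pi .$$

Section II defines the models. Section III bounds the fluctuations of a block order parameter, which gives a lower bound on the stiffness tensor. Section IV gives a matching upper bound on its trace. Together they force the stiffness about the local director to stay small, and this fixes the constant. Section V deduces the behaviour of $\xi$.

Several ideas are borrowed. Testing with two non-commuting rotations over many scales comes from [11] and is also used in [14]. Iterating a stiffness bound, and then applying percolation to coarse orientation variables, is the strategy of the $O(4)$ work [13], as described by Pei [15]. Pei notes that his use of it does not reach three components. No theorem of [11–15] is used below.

## II. Definitions of the models

### A. Models and observables

Unit vectors $\mathbf S_x\in\mathbb R^3$ occupy a periodic $L\times L$ lattice, with $L$ a power of two and $k_B=1$. The Gibbs measure $\mu$, with expectation $\langle\cdot\rangle$, has weight $e^{-H}$, where

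$$H=\frac\beta2\sum_{e=(x,y)}|q_x-q_y|^2 .$$

- For the Heisenberg model, the pair energy is $-J\,\mathbf S_x\cdot\mathbf S_y$. We put $q=\mathbf S$, $\beta=J/T$ and $\kappa=2$.
- For the LL-model, it is $-JP_2(\mathbf S_x\cdot\mathbf S_y)$. We put $q=(\mathbf S\mathbf S^T-\frac13)/\sqrt2$, $\beta=3J/T$ and $\kappa=6$.

In both cases $q$ ranges over a surface $\mathcal M$ of Gauss curvature one, in an irreducible representation $\mathbb V$ of $SO(3)$. One has $\Delta_{\mathcal M}q=-\kappa q$, and $|\zeta q|=|\zeta\times\mathbf S|$ for $\zeta\in so(3)\cong\mathbb R^3$.

In any limit state as $L\to\infty$, let $G(x)=\langle q_0\cdot q_x\rangle$ and $1/\xi=-\lim n^{-1}\ln G(n,0)$. The limit exists by reflection positivity. Let $\bar q_\ell$ be the mean of $q$ over a block of side $\ell$.

A twist is a bond field $A_e\in so(3)$ which replaces $q_y$ by $e^{A_e}q_y$ on the bond $e$. It changes $H$ by $\Delta H(A)$, with linear part $j(A)$.

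Let $Q$ be a closed square of side $\ell$, called a cell, with fixed boundary spins $\omega$. Its free energy $F_Q(\omega,A)$ is minus the logarithm of its partition function, boundary bonds having weight $\frac12$. Let $\mathcal J_Q$, $\Upsilon_Q$, $F_Q'''$ be the first three derivatives at $A=0$.

The stiffness tensor $a_Q$, or $a_\ell$, is $\ell^{-2}\Upsilon_Q$ restricted to constant twists $A\in\mathbb R^2\otimes so(3)$. It is a $6\times6$ matrix. Since $\Upsilon_Q$ is the mean second derivative of the energy minus a variance, $\operatorname{tr}a_Q\le4\beta$.

**Theorem.** *For both models, in any limit state, the following holds as $\beta\to\infty$.*

*(i) $\ln\xi=(2\pi+o(1))\beta$.*

*(ii) If $\ell$ is a power of two and $\ln\ell/(2\pi\beta)\to t$, then*

$$\frac{\langle\operatorname{tr}a_\ell\rangle}{4\beta}\to(1-t)_+,\qquad \frac{\langle|\bar q_\ell|^2\rangle}{|q|^2}\to(1-t)_+^{\kappa}.$$

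### B. Conventions and tools

We fix a small $\varepsilon$, then $\delta$ small in terms of $\varepsilon$, and let $\beta\to\infty$. Estimates are uniform in large $L$. Constants $C$ may depend on $\varepsilon$ and $\delta$, those in $O_\varepsilon$ only on $\varepsilon$, and $C_0$ is absolute.

Put $\lambda=2^{\lfloor\sqrt\beta\rfloor}$. A quantity is *negligible* if it is $O(\beta^C/\lambda)$. Block sides are powers of two below $e^{10\beta}$, and $N_r=(L/r)^2$. Given a measure $\nu$, the symbol $\mathbb E$ averages over $\nu$ and over a uniformly chosen block. "W.h.p." means with probability $1-o(1)$ in this sense.

**Entropy.** If $\mathrm{Ent}(\nu)$ is the entropy relative to $\mu$, then

$$E_\nu Y\le\ln\langle e^Y\rangle+\mathrm{Ent}(\nu),\tag{1}$$

with equality for $\nu\propto e^Y\mu$. We call $\nu$ *$r$-tame* if $\mathrm{Ent}(\nu)\le N_r/\lambda$.

Suppose that $\langle e^{\sum t_iY_i}\rangle\le e^{\sum t_i^2+\gamma n}$ for all $t\in\mathbb R^n$, and that $\mathrm{Ent}(\nu)\le\gamma n$. Then

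$$\frac1n\sum_iE_\nu\big[Y_i^2;\,|Y_i|\ge u\big]\le32\,(e^{-u^2/16}+\gamma).\tag{2}$$

Indeed, Gaussian integration gives $\langle e^{\sum_{i\in I}Y_i^2/8}\rangle\le2^{|I|/2}e^{\gamma n}$. Expand $\prod_i(1+e^{-u^2/16}e^{Y_i^2/8})$ and use (1).

**Reflection positivity.** We use Gaussian domination [16] and the diamagnetic inequality,

$$\langle e^{\sum u_e\cdot\nabla_eq}\rangle\le e^{\|u\|^2/2\beta},\qquad\langle e^{-\Delta H(A)}\rangle\le1 .\tag{3}$$

The second follows from the proof of Lemma 1 with $u=0$, applied in both directions. Since $|\Delta H-j|\le C_0\beta\|A\|^2$, it gives

$$\langle e^{j(A)}\rangle\le e^{C_0\beta\|A\|^2},\qquad\langle e^{t\Delta H(A)}\rangle\le e^{C_0(1+t^2)\beta\|A\|^2}.\tag{4}$$

For an event $E$ in a closed $r$-block, let $E^\times$ be the event that all its mirror images occur, and put $\|E\|=\mu(E^\times)^{1/N_r}$. This chessboard norm is subadditive. The probability that given events occur in distinct blocks is at most the product of their norms [17].

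**Rare events.** Start with $\Lambda=\beta^3$, and call $E$ *rare* if $\|E\|\le e^{-\Lambda}$. Call $\nu=\mu(\cdot\,|E^\times)$ *admissible at scale $R$* if $E$ depends on the boundary of an $R$-block and $\|E\|\ge e^{\beta^2-\Lambda}$. This includes $\nu=\mu$.

Such a measure is $(R/\lambda)$-tame. By the chessboard estimate, it gives probability at most $e^{-\beta^2}$ to a rare event in any given smaller block. Our block quantities are bounded by $e^{C\beta}$, so rare events can be ignored in their expectations.

**(P)** Let $X$ be a reflection invariant function of the boundary of an $R$-block. If $\mathbb EX\le x$ for every measure admissible at scale $R$, then $\|\{X>x\}\|<e^{\beta^2-\Lambda}$, since otherwise we could condition on this event. We lower $\Lambda$ by $\beta^2$, and $\{X>x\}$ becomes rare.

We use (P) only $O(\ln\beta)$ times, so $\Lambda\ge\beta^3/2$ throughout.

## III. Analysis of the order parameter

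### A. Block spins

Let $\Pi$ be the nearest point projection onto $\mathcal M$. Choose an equivariant polynomial $p:\mathbb V\to\mathbb V$ within $\delta^3$ of $\Pi$, in $C^1$ norm, on a fixed neighbourhood of $\mathcal M$. Let $\ell_1$ be the power of two nearest to $e^{2\pi\delta\beta}$. Put $\ell_k=\ell_1^k$ for $k\le k_*=\lfloor(1-\varepsilon)/\delta\rfloor$.

Starting from $\Psi_0=\Phi_0=q$, we define two piecewise constant fields:

- on each $\ell_{k+1}$-block, $\Psi_{k+1}=p(\text{mean of }\Psi_k)$;
- on each row of such a block, called a segment, $\Phi_{k+1}=p(\text{mean of }\Phi_k)$.

Put $\Gamma_k=\ell_k\,d\Phi_k\,d\Phi_k^T$. Then $\Gamma_0=1$ and $\Gamma_{k+1}=dp\,(\text{mean of }\Gamma_k)\,dp^T$. All these fields are bounded by $C$. We write $\bar\Phi_k,\bar\Gamma_k$ for means over the rows of an $\ell_k$-block.

**Proposition.** *There are numbers $s_0=1$, $s_1=1+O(\delta)$ and, for $k\ge1$, $s_{k+1}=s_k(1+\delta s_k+O_\varepsilon(\delta^{3/2}))$, such that for every $\ell_k$-tame $\nu$:*

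*(a) $\mathbb E|\bar\Phi_k-\Psi_k|^2\le C/\beta^2$.*

*(b) W.h.p., $\operatorname{dist}(\Psi_k,\mathcal M)\le\delta^3$ and $\bar\Gamma_k\le s_k$. If $k\ge1$, also $\bar\Gamma_k\le s_kP+\delta^2$, where $P$ is the tangent projector at $\Pi(\Psi_k)$.*

*The same holds with columns in place of rows.*

The recursion gives $1/s_k=1-k\delta+O_\varepsilon(\sqrt\delta)$. The case $k=0$ is trivial, and the rest of this section is the induction.

### B. Gaussian domination for block spins

The first lemma does not use the induction hypothesis. It plays the role of the Lyons-Zheng bound for reversible diffusions [18].

**Lemma 1.** *Let $u_e\in\mathbb V$ and $A_e$ be constant on the vertical bonds above each segment of length $\ell_k$, with $\ell_k|u_e|\le\lambda^{-1/2}$. Let $Y_t$ be a bounded function of row $t$, and put*

$$X=\sum_{e=(x,y)\text{ vertical}}\Big[u_e\cdot\big(e^{A_e}\Phi_k(y)-\Phi_k(x)\big)-\frac{u_e\cdot(\Gamma_k(x)+\Gamma_k(y))u_e}{4\beta}\Big].$$

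*Then*

$$\ln\big\langle e^{-\Delta H(A)+\sum Y_t+X}\big\rangle\le\frac1L\sum_t\ln z_t+\frac{C\|u\|^2}{\beta^2}+CL^2e^{-100\beta}.$$

*Here $z_t$ is the same expectation without $X$ and without vertical twists, with $Y_t$ and the horizontal twists of row $t$ copied on all rows.*

*Proof.* Two adjacent segments, with configurations $z,z'$, are coupled by $e^{\beta z\cdot z'}=(\psi_z,\psi_{z'})$. The $\psi_z$ are coherent vectors in Fock space, with $c_i\psi_z=z_i\psi_z$ and $[c_i,c_j^\dagger]=\delta_{ij}/\beta$.

Put $h=\ell_ku$, $\varphi=h\cdot\Phi_k$ and $\mathsf B=\varphi(c)-\varphi(c^\dagger)$. This operator is antisymmetric. The symbol $\sigma_i=e^{-\beta z\cdot z'}(\psi_z,\mathsf B^i\psi_{z'})$ obeys

$$\sigma_{i+1}=\big[\varphi(z'+\partial_z/\beta)-\varphi(z)\big]\sigma_i .$$

Measure polynomials by the sum of the moduli of their coefficients. Then $\varphi$ has bounded degree, $\|\varphi\|\le C|h|$ and $\|\partial_j\varphi\|\le C|h|/\ell_k$. Also $\sum_j\|\partial_jf\|\le\deg f\,\|f\|$. So every term of the recursion containing a derivative gains a factor $1/\ell_k$. With $\Delta=\varphi(z')-\varphi(z)$, we obtain $\sigma_1=\Delta$ and

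$$\sigma_2=\Delta^2-\frac{\nabla\varphi(z)\cdot\nabla\varphi(z')}\beta+O\Big(\frac{|h|^2}{\beta^2\ell_k}\Big),\qquad\sigma_i=\Delta^i+O\Big(\frac{(\beta^C|h|)^i}{\ell_k}\Big)\quad(3\le i\le2\beta).$$

Let $\mathsf E(x)$ be the Taylor polynomial of $e^{x/2}$ of degree $\lfloor\beta\rfloor$. Put $U(z)=\mathsf E(-\mathsf B)\psi_z$ and $V(z)=\mathsf E(\mathsf B)\psi_{e^Az}$. Since $\mathsf E(x)\mathsf E(-x)=1$ up to order $\lfloor\beta\rfloor$, both families have Gram kernel $e^{\beta z\cdot z'}(1+O(e^{-100\beta}))$. Writing $z''=e^Az'$, we also have

$$\ln\frac{(U(z),V(z'))}{e^{\beta z\cdot z''}}\ge\varphi(z'')-\varphi(z)-\frac{|\nabla\varphi(z)|^2+|\nabla\varphi(z'')|^2}{4\beta}-\frac{C|h|^2}{\beta^2\ell_k}-Ce^{-100\beta}.$$

By equivariance, $\Gamma_k(z'')=e^A\Gamma_k(z')e^{-A}$. In $X$, $\Gamma_k(y)$ is understood to be transported in this way, which does not change its norm.

Take tensor products over the segments of a row. Up to these errors, the partition function is at most the trace of the product of the operators $\int\rho_t(dz)\,|V_{t-1}(z))(U_t(z)|$, where $\rho_t$ is the weight of row $t$. Each is a product of two maps between Fock space and $L^2(\rho_t)$. The $2L$-th power of the Schatten $2L$-norm of either map is the trace of the $L$-th power of its Gram kernel. Up to the stated error, this is the partition function of $z_t$. Hölder's inequality for traces concludes. ∎

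Let $r\ge\lambda\ell_k$, and let $m(t)$ be the mean of $\Phi_k$ on row $t$ of an $r$-block. For $r$-tame $\nu$,

$$\mathbb E|m(t)-m(t')|^4\le C/\beta^2.\tag{5}$$

To see this, let $Y_i$ be a component of $\sqrt\beta\,(m(t)-m(t'))/C$ in block $i$. Lemma 1, with $u$ constant between the two rows, gives the hypothesis of (2) for $|t_i|\le\beta$, with $\gamma=1/\lambda$. Larger $t_i$ are trivial because $|Y_i|\le\sqrt\beta$. Now multiply (2) by $2u$ and integrate over $u\le\sqrt\beta$.

We next treat both directions at once. Let $r\ge\lambda\ell_k$. Attach $g_i\in\mathbb V$, with $|g_i|\le\beta$, to each pair $i$ of adjacent $r$-blocks. It defines a field on the bonds parallel to $i$, equal to $\sqrt\beta g_i/r$ between the two blocks and decreasing linearly to zero across each of them. Let $u$ be the sum of these fields.

In direction $\mu$, take the twist $A_e=A_\mu/(r\sqrt\beta)$, with $|A_\mu|\le1$ constant on each $r$-block. If $\nabla_i\Psi_k$ is the difference of the two block means, put

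$$Y=-\Delta H(A)+\sqrt\beta\sum_ig_i\cdot\nabla_i\Psi_k+\sum_{e=(x,y)}u_e\cdot A_e\Psi_k(x).$$

**Lemma 2.** *Assume the Proposition at level $k$. For any fixed $g_0$,*

$$\ln\langle e^Y\rangle\le\sum_i\varrho(g_i)+o(N_r),$$

*where $\varrho(g)=s_k|g|^2/2$ if $|g|\le g_0$ and $\varrho(g)=C|g|^2$ otherwise, with $C$ independent of $g_0$.*

*Proof.* The optimal $\nu$ in (1) has entropy at most $\ln\langle e^{2Y}\rangle+2\ln\langle e^{-Y}\rangle$. By (4) this is at most $C\beta^2N_r$, so $\nu$ is $\ell_k$-tame.

Replace $\Psi_k$ by $\Phi_k$ in $Y$. The fields $u$ and $uA$ have negligible relative variation across an $\ell_k$-block. Hence, by (a), $E_\nu Y$ changes by at most $C\beta^{-1/2}\sum|g_i|+o(N_r)$. After summation by parts, the vertical sources are those of Lemma 1, up to a negligible error per $r$-block. Put the horizontal sources into the $Y_t$.

Inside an $r$-block, $u$ is a convex combination of its values on two opposite sides. So by (b), the quadratic term of $X$ and the error above have total expectation at most $\sum_{\rm vertical}\varrho(g_i)+o(N_r+\sum|g_i|^2)$. Inequality (1) and Lemma 1 therefore bound $\ln\langle e^Y\rangle$ by this amount plus the mean of the $\ln z_t$.

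Each $z_t$ contains only horizontal sources and twists. Repeat the argument with its own optimal measure, passing from the row field to the column field through (a). This gives the horizontal $\varrho(g_i)$, and no source remains. ∎

If $A=0$, the restriction $|g_i|\le\beta$ can be dropped, since a larger source contributes at most $|g_i|^2$. If also $k=0$, the bound holds for all $r\ge1$ by (3).

### C. Fluctuations inside a block

**Lemma 3.** *Assume the Proposition up to level $k$. Let $\lambda\ell_k\le R\le\ell_{k+1}$ and let $\nu$ be $R$-tame. W.h.p., the empirical distribution of $\Psi_k$ in an $R$-block has covariance at most $\delta s_k+o(1)$ and fourth central moment at most $C_0(\delta s_k)^2$.*

*Proof.* Fix a power of two $K$. Consider a box of $K\times K$ blocks of side $r$, with $\lambda\ell_k\le r\le R/K$. Let $V$ be the empirical covariance of the block means.

Let $\phi_n$ and $\epsilon_n>0$ be the normalised eigenvectors and the eigenvalues of the Neumann Laplacian of the $K\times K$ grid. The numbers $w_n=1/(K^2\epsilon_n)$ satisfy

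$$\sum w_n=\frac{\ln K}{2\pi}+O(1),\qquad\sum w_n^2=O(1).$$

For a unit $e\in\mathbb V$, use Lemma 2 with $g=e\sum_n\zeta_n\sqrt{tw_n/\epsilon_n}\,\nabla\phi_n$. Here $t$ is a small constant, and the $\zeta_n$ are independent standard Gaussians in each box. Integration over $\zeta$ turns the source into $\exp(t\beta\,e\cdot Ve/2)$. As $g_0\to\infty$, the bound per box tends to

$$\prod_n(1-ts_kw_n)^{-1/2}\le C\exp\frac{ts_k\ln K}{4\pi}.$$

Sum over all subsets of boxes, and over $e$ in a net of mesh $1/(4+\ln K)$ in each box. Then (1) gives

$$\mathbb E\,x\le\frac{C\ln(2+\ln K)}\beta,\qquad x:=\Big(\|V\|-\frac{s_k\ln K}{2\pi\beta}\Big)_+.\tag{6}$$

Now fix the spins and choose a uniform site of the $R$-block. The means over the blocks of side $R/K^i$ containing it form a bounded martingale. Stop it at a side $r_0\in[\lambda\ell_k,K\lambda\ell_k)$.

There are at most $2\pi\delta\beta/\ln K$ steps. The total covariance is thus at most $\delta s_k+X$, where $X$ is the sum of the mean excesses $x$. By (6), $\mathbb EX\le C\ln(2+\ln K)/\ln K$.

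An increment $d$ satisfies $|d|^2\le\min(C,K^2\operatorname{tr}V)$. Distinguishing whether $x\le\beta^{-2/3}$, its conditional fourth moment is at most $Cx+C_K\beta^{-4/3}$. A step from displacement $y$ raises the fourth moment by at most $8|y|^2\operatorname{tr}V+3E|d|^4$. The total is at most $C_0(\delta s_k)^2+CX+o(1)$.

The variance of $\Psi_k$ inside $r_0$-blocks is $O(\ln\lambda/\beta)=o(1)$ in mean. This follows from (6) at level $k-1$, with $K=2$, because $p$ is Lipschitz on bounded sets. For $k=0$, (6) itself holds down to $r=1$. Let $K\to\infty$ after $\beta\to\infty$. ∎

### D. Proof of the Proposition

The mean over rows of $p(m(t))$ differs from $p$ of the mean by at most $C$ times the variance of $m(t)$. So (a) at level $k+1$ follows from (a) at level $k$ and (5).

Let $m$ be the mean of $\Psi_k$ in an $\ell_{k+1}$-block. By (5) and (a), w.h.p.

$$\bar\Gamma_{k+1}=dp(m)\,(\text{mean of }\bar\Gamma_k)\,dp(m)^T+o(1).$$

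Let $\mathrm{II}$ be the second fundamental form at $\Pi(m)$, and $\pi$ the tangential part of $\Psi_k-\Pi(m)$. A bar now denotes the mean over the block. Taylor expansion and Lemma 3 give

$$m=\Pi(m)+\tfrac12\overline{\mathrm{II}(\pi,\pi)}+O_\varepsilon(\delta^{3/2}).\tag{7}$$

In particular $\operatorname{dist}(m,\mathcal M)=O_\varepsilon(\delta)$, which settles the step from $k=0$. For a unit tangent vector $e$, with the same error,

$$|d\Pi(m)^Te|^2=1+\overline{\mathrm{II}(\pi,\pi)}\cdot\mathrm{II}(e,e),\qquad\overline{|Pe|^2}=1-\overline{|\mathrm{II}(\pi,e)|^2}.$$

By the Gauss equation, the product is $1+\overline{|\pi\wedge e|^2}$ to this order. By Lemma 3 it is at most $1+\delta s_k+O_\varepsilon(\delta^{3/2})$. Since $dp=d\Pi+O(\delta^3)$, this proves (b). ∎

## IV. Calculation of the stiffness modulus

### A. Exact identities

Divide the torus into cells of side $\ell\ge\lambda$. The spins on their boundaries form the *skeleton*, whose weight is $e^{-F}$ with $F=\sum F_Q$. We likewise drop the index $Q$ from sums of $\mathcal J_Q$ and $\Upsilon_Q$. For a larger block $B$,

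$$\Upsilon_B(A,A)=\langle\Upsilon(A,A)\,|\,\partial B\rangle-\operatorname{Var}(\mathcal J(A)\,|\,\partial B).\tag{8}$$

Let $L_\zeta$ be the derivative under $q_x\to e^{t\zeta_x}q_x$. This rotation amounts to $e^{A_e}\to e^{-t\zeta_x}e^{A_e}e^{t\zeta_y}$. Hence $L_\zeta$ differentiates $F_Q(\omega,A)$ along

$$\dot A=\nabla\zeta+[A,\bar\zeta]+\tfrac1{12}[A,[A,\nabla\zeta]]+O(A^3),\qquad\bar\zeta_e=\tfrac12(\zeta_x+\zeta_y).\tag{9}$$

In particular $L_\zeta F=\mathcal J(\nabla\zeta)$. If $\zeta$ has a fixed axis and vanishes on $\partial B$, integration by parts gives

$$\langle\mathcal J(\nabla\zeta)^2\,|\,\partial B\rangle=\langle\Upsilon(\nabla\zeta,\nabla\zeta)\,|\,\partial B\rangle.\tag{10}$$

For smooth $A$ put $\|A\|_Q=\max_{i\le2}\ell^{1+i}\sup_Q|\nabla^iA|$. Outside a rare event,

$$\langle|j_Q(A)|^3\,|\,\partial Q\rangle\le\beta^{10}\|A\|_Q^3\quad\text{for all smooth }A.$$

Indeed, $A$ is a combination of $O(\ell^2)$ fixed plane waves of amplitude $1/\ell$, with absolute coefficient sum at most $C_0\|A\|_Q$. By (4), the event that one of their currents exceeds $\beta^3$ has norm at most $e^{-\beta^5/C_0}$. So it is rare that its conditional probability given $\partial Q$ exceeds $e^{-\beta^2}$.

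We call such cells *regular*. On them, $\Upsilon_Q$ and $F_Q'''$ are bounded by $\beta^C$ in the norm $\|\cdot\|_Q$. We shall also use the elementary bound

$$-\ln Ee^{-X}\le EX-\tfrac12\operatorname{Var}X+C_0E|X-EX|^3.\tag{11}$$

On regular cells it gives $F_Q(A)-F_Q(0)\le\mathcal J_Q(A)+\frac12\Upsilon_Q(A,A)+\beta^C\|A\|_Q^3$ for $\|A\|_Q\le1$.

### B. The lower bound

Let $\bar a$ be the mean of $a_Q$ over a block $D$ of side $\lambda^2\ell$, and $\bar a_-$ its negative part. Put $\alpha_k=\beta/s_k$.

**Lemma 4.** *Let $\nu$ be admissible at a scale at least $\lambda^3\ell$.*

*(i) $\mathbb E\|\bar a_-\|$ is negligible.*

*(ii) Let $k\ge1$ and $\ell_k\le\ell\le\lambda^3\ell_k$. Let $n_D$ be the axis of $\Pi(\text{mean of }\Psi_k\text{ on }D)$. Then w.h.p.*

$$\bar a\ge\alpha_k\,1\otimes(1-n_Dn_D^T)-O_\varepsilon(\delta)\beta .$$

*Proof.* Use Lemma 2 with $r=\lambda\ell$. Take $A_\mu$ and $g_\mu$ constant inside each $D$, and $g=0$ between different blocks $D$. We may choose them from a finite net, as functions of the skeleton. This costs the logarithm of the size of the net per block $D$, which is negligible per $r$-block.

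Integrate out the interiors of the cells with (11), and apply (1) to the skeleton. Then average the inequalities for $(A,g)$ and $(-A,-g)$.

The terms linear in $(A,g)$ cancel. In a cell, the twist has norm $O(1/\lambda)$ and the source is $O(\sqrt\beta/\lambda^2)$. So the cubic terms, the contribution of the source to the variance, and the effect of the bonds on $\partial D$ are all $O(\beta^C/\lambda^3)$ per cell. What remains, per $r$-block, is

$$\mathbb E\Big[\frac{\bar a(A,A)}{2\beta}-\sum_\mu g_\mu\cdot A_\mu\psi+\frac{s_k}2\sum_\mu|g_\mu|^2\Big]\ge-o(1).$$

Here $\psi$ is the mean of $\Psi_k$ on $D$, conditioned on the skeleton.

Choose $g_\mu$ close to $A_\mu\psi/s_k$ and $A$ close to the worst direction, and let the mesh tend to zero. We get $\bar a(A,A)\ge\alpha_k\sum|A_\mu\psi|^2-o(\beta)|A|^2$ w.h.p.

Cells are independent given the skeleton, so w.h.p. $\psi$ is within $o(1)$ of the actual mean. By Lemma 3, that mean is within $O_\varepsilon(\delta)$ of $\mathcal M$. This proves (ii).

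For (i), take $g=0$ and a net of mesh $1/\lambda$, and use the exact inequality (3). All errors are then negligible. ∎

### C. The decrease with the scale

Given an oriented orthonormal frame $e_1,e_2,e_3$ of $so(3)$, write $a^{ij}$ for the $2\times2$ spatial blocks of $a$.

**Lemma 5.** *Suppose that $a_Q\le b$ outside a rare event, with $\beta^{-2}\le b\le10\beta$. Let $m=\lambda^4\ell$ and $M=me^\tau$, with $\tau\ge3$. Let $\nu$ be admissible at scale $\lambda^2M$. In each block $B$ of side $\lambda M$, let the frame depend on $\partial B$. Then for a lattice direction $v$ and $0\le t\le1$, up to a negligible error,*

$$\begin{aligned}\mathbb E\,a_B^{33}(v,v)\le{}&\mathbb E\big[\bar a^{33}-2t\tau(\bar a^{11}+\bar a^{22}-\bar a^{33})\big](v,v)\\&+t^2\big[4\pi\tau b^2+C_0\big(b^2+\tau\,\mathbb E\|\bar a^{12}\|^2+b\tau^2\big)\big].\end{aligned}$$

*Proof.* We bound the variance in (8) from below with a test variable $W$.

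*The test variable.* Smooth the function $\min(\tau,\ln_+(M/|z|))$ on unit scale in $\ln|z|$, and multiply it by $v\cdot z$. The result $w_0(z)$ equals $\tau\,v\cdot z$ for $|z|\le m/3$ and vanishes for $|z|\ge3M$. For $3m\le|z|\le M/3$ one has $\Delta w_0=-2v\cdot z/|z|^2$. Thus

$$\int|\nabla^2w_0|^2=4\pi\tau+O(1),\qquad|\nabla w_0|\le C_0\tau,\qquad|\nabla^iw_0|\le C_i(m+|z|)^{1-i}\quad(i\ge2).\tag{12}$$

Let $\theta$ be a cutoff, smooth on scale $M$, which vanishes near $\partial B$ and equals one at distance $2M$ from it. Put $w(x,y)=\theta(x)\theta(y)w_0(x-y)$. With $L_x^i$ the rotation of the skeleton spin $x$ about $e_i$, define

$$W=e^F\sum_{x,y}w(x,y)L_x^1L_y^2\,e^{-F}.$$

It has zero mean given $\partial B$. The layer where the cutoff matters is a fraction $O(1/\lambda)$ of $B$. The bounds below hold there with $\beta^C$ on the right, so it is negligible.

*The covariance.* Integrate by parts twice. Two applications of (9) give

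$$\begin{aligned}L_{he_2}L_{fe_1}\mathcal J(ve_3)={}&-\Upsilon^{11}(\bar hv,\nabla f)+\Upsilon^{22}(\bar fv,\nabla h)+\Upsilon^{33}(v,\bar h\nabla f)\\&+F'''(ve_3,\nabla fe_1,\nabla he_2).\end{aligned}$$

On a cell outside the layer, $w=\tau\,v\cdot(x-y)$. This is a sum of two products $f(x)h(y)$, each with a constant factor, so the last term vanishes. Up to a negligible error,

$$|B|^{-1}\,\mathbb E[\mathcal J(ve_3)W]=-\tau\,\mathbb E(\bar a^{11}+\bar a^{22}-\bar a^{33})(v,v).\tag{13}$$

*A bound on currents.* Consider $n=N_{32M}$ twists $A_i$ with $\|A_i\|\le1$, supported on disjoint sets of cells. By (4), Jensen's inequality and (2), the mean of $\mathcal J(A_i)^2$ is at most $C_0\beta$, and values $|\mathcal J(A_i)|>\beta$ contribute negligibly.

Call $A$ *slow* if

$$\sum_Q\|A\|_Q^2\le1,\qquad\max_Q\|A\|_Q\le\frac1\lambda,\qquad\sum_Q\|A-A(x_Q)\|_Q^2\le\frac1{\lambda^2},$$

where $x_Q$ is the centre of $Q$. For slow twists,

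$$\mathbb E\,\mathcal J(A_i)^2\le C_0b.\tag{14}$$

To prove it, call $i$ good if $|\mathcal J(A_i)|\le\beta$ and all its cells are regular with $a_Q\le b$. For good $i$ and $|s|\le\beta^3$, (11) gives

$$s\mathcal J(A_i)\le F(0)-F(-sA_i)+C_0bs^2.$$

Sum over the possible sets of good indices and use (3). The variables $Y_i=\mathcal J(A_i)1_{\rm good}/\sqrt{C_0b}$ then satisfy the hypothesis of (2) with $\gamma=1$, the range $|t_i|>\beta^2$ being trivial. This proves (14).

*The variance.* Put $\chi(x)=\sum_yw(x,y)L_y^2F$. The $L_x^1$ commute, so integration by parts gives

$$\mathbb EW^2=\mathbb E\,\Upsilon^{11}(\nabla\chi,\nabla\chi)+\mathbb E\sum_{x,x'}(L_x^1\chi(x'))(L_{x'}^1\chi(x)).\tag{15}$$

In these terms we may replace $\Upsilon$ by $a_Q$ or by $\bar a$, freezing its arguments on $Q$ or on $D$. The error carries an extra derivative of $w$. By (12) it is $O(\beta^C\lambda^2\ell/m)$ per unit area, which is negligible. For random arguments, suprema on a block are controlled by Sobolev's inequality, and second moments by (10) or by the bound on currents.

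In the first term of (15), use $a_Q\le b$, then (10), then $a_Q\le b$ again. By (12) it is at most $b^2(4\pi\tau+C_0)|B|$.

For the second term, (9) gives

$$L_{fe_1}L_{he_2}F=\Upsilon^{12}(\nabla f,\nabla h)-\mathcal J(\bar f\,\nabla h\,e_3).$$

So it is a sum over two positions, with three kinds of contributions.

- Two factors $\bar a^{12}$ come with the kernel $\nabla^2w\,\nabla^2w$. By (12) they give at most $C_0\tau\,\mathbb E\|\bar a^{12}\|^2|B|$.

- One factor $\bar a^{12}$ and one current come with $\nabla^2w\,\nabla w$. For a fixed position of $\bar a^{12}$, this kernel is $C_0\tau^{3/2}$ times a slow twist. Group the positions modulo $32M$ and use (14). The result is at most $C_0(b\tau^3\,\mathbb E\|\bar a^{12}\|^2)^{1/2}|B|$, hence at most $C_0(\tau\,\mathbb E\|\bar a^{12}\|^2+b\tau^2)|B|$.

- Two currents come with $\nabla w\,\nabla w$. Apart from cutoffs, this is a sum of translation invariant kernels $k$, each a product of two factors $\nabla w_0$ or $w_0/M$. Each factor is a sum of $O(\tau)$ bounded smooth dyadic pieces, so $\int|\hat k(p)|(1+m|p|)\,dp\le C_0\tau^2$. Insert a smooth partition of unity on scale $M$ and expand $k$ in plane waves. Use (14) for $|p|\le\lambda/m$ and the bound $C_0\beta$ for larger $p$. The result is at most $C_0b\tau^2|B|$.

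Finally, insert $\operatorname{Var}\mathcal J\ge-2t\langle\mathcal JW\rangle-t^2\langle W^2\rangle$ in (8). ∎

### D. The one-loop law

We show by induction on $1\le k\le k_*$ that, outside a rare event,

$$\operatorname{tr}a_{\ell_k}\le4\alpha_k+\eta_k\beta,\qquad\delta\le\eta_k=O_\varepsilon(\sqrt\delta).\tag{16}$$

For $k=1$ this follows from $\operatorname{tr}a\le4\beta$, with $\eta_1=O(\delta)$.

Assume (16). By (8) and (P), the same bound, increased by one, holds at scale $\lambda^3\ell_k$. For cells of either size, the lower bound of Lemma 4 has the same trace up to $O_\varepsilon(\eta_k)\beta$. Hence, w.h.p.,

$$\bar a=\alpha_k\,1\otimes(1-n_Dn_D^T)+O_\varepsilon(\eta_k)\beta.\tag{17}$$

The exceptional event is harmless in first and second moments, because $\|\bar a\|\le4\beta+6\|\bar a_-\|$, and $\|\bar a_-\|\le\beta^C$ on regular cells.

The largest eigenvalue is convex. So (17) for cells of side $\ell_k$, with (8) and (P), gives outside a rare event

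$$a_{\lambda^3\ell_k}\le b_k:=\alpha_k+O_\varepsilon(\eta_k)\beta.\tag{18}$$

Apply Lemma 5 with $\ell=\lambda^3\ell_k$ and $\lambda^2M=\ell_{k+1}$. Then $\tau=2\pi\delta\beta+o(\beta)$.

Let $e_3$ be the axis of $\Pi(\text{mean of }\Phi_k\text{ on the bottom side of }B)$, chosen arbitrarily if this is undefined. By (5), (a) and Lemma 3, $\mathbb E|n_D\times e_3|^2=O_\varepsilon(\delta)$. So (17) gives

$$\mathbb E(\bar a^{11}+\bar a^{22}-\bar a^{33})(v,v)=2\alpha_k+O_\varepsilon(\eta_k)\beta,\qquad\mathbb E\|\bar a^{12}\|^2=O_\varepsilon(\eta_k)\beta^2.$$

With $t=1/(2\pi\alpha_k)$, the entry $a^{33}(v,v)$ decreases in mean by at least $(\tau/\pi)(1-O_\varepsilon(\eta_k))$, for both directions $v$. By (8), the other diagonal entries do not increase. The trace therefore decreases by at least $4\delta\beta(1-O_\varepsilon(\eta_k))$.

On the other hand, $\alpha_k-\alpha_{k+1}=\delta\beta(1+O_\varepsilon(\sqrt\delta))$. By (8) and (P), we get (16) at level $k+1$ with

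$$\eta_{k+1}=\eta_k(1+O_\varepsilon(\delta))+O_\varepsilon(\delta^{3/2}).$$

There are at most $1/\delta$ steps, so $\eta_k$ stays $O_\varepsilon(\sqrt\delta)$.

### E. Beyond the one-loop scale

At scale $\ell_{k_*}\le e^{2\pi\beta}$ we have $\operatorname{tr}a\le5\varepsilon\beta$ outside a rare event.

Suppose more generally that $\operatorname{tr}a\le b$ outside a rare event at some scale, with $b\ge\beta^{-2}$. By Lemma 4(i), (8) and (P), we have $a\le2b$ at a scale $\lambda^3$ times larger. There, up to negligible errors, $\operatorname{tr}a\le b$ and $\mathbb E\|\bar a\|^2\le b^2$.

Apply Lemma 5 with $\tau\in[3+b,4+b]$ and $t=c/\tau$. Sum over both $v$ and over the three cyclic permutations of a fixed frame. For a small absolute $c$,

$$\mathbb E\operatorname{tr}a_B\le(1-2c)b+C_0c^2b\le(1-c)b.$$

By (8) and (P), we can replace $b$ by $(1-c)b$, while the logarithm of the scale increases by $b+O(\sqrt\beta)$. After $O(\ln\beta)$ steps, outside a rare event,

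$$a_{\ell_*}\le\frac2\beta,\qquad\ln\ell_*\le(2\pi+C_0\varepsilon)\beta.\tag{19}$$

## V. Revisiting the behaviour at large distances

### A. Finite rotations

Let $R=\lambda\ell_*$. Fix a smooth map $g$ from the unit square to $SU(2)$, and rescale it to an $R$-block $B$. Put $\Delta_g=F_B(g\omega)-F_B(\omega)$.

**Lemma 6.** *For every $\gamma>0$, the norm $\|\{\Delta_g>\gamma\}\|$ tends to zero as $\beta\to\infty$.*

*Proof.* Extend $g$ to the torus by reflections. A change of variables on the skeleton gives $\langle\prod_Be^{-\Delta_g}\rangle=1$. Hence

$$\|\{\Delta_g<-u\}\|\le e^{-u}.\tag{20}$$

The square is contractible, so $g$ is a finite product of maps close to the identity. It is therefore a finite product of maps $e^{fe}$, with $f$ smooth and $e$ a fixed axis. It suffices to pass from $g$ to $e^{fe}g$.

Put $\phi(t)=\Delta_{e^{tfe}g}$. Its second derivative is $\Upsilon_B(\nabla fe,\nabla fe)$, evaluated at the rotated boundary spins. By (19), (8) and (P), this quantity exceeds $C/\beta$ only on a rare event $E$.

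By Cauchy-Schwarz and (4), the preimage of $E$ under the rotation has norm at most $e^{C\beta}\|E\|^{1/2}$. Fix $u$ and take a grid of $e^{C\beta}$ values of $t$. We find $\phi''\le C/\beta$ on $[-u^2,1]$, outside an event of vanishing norm. Then

$$\phi(1)\le\phi(0)+\frac{\phi(0)-\phi(-u^2)}{u^2}+o(1).$$

By (20), $\phi(-u^2)\ge-u$ outside an event of norm $e^{-u}$. Let $u\to\infty$ after $\beta\to\infty$. ∎

### B. Exponential decay

We use a cluster representation of Edwards-Sokal type [19]. Fix an axis $e$, and give the corners of the $R$-blocks independent uniform labels $\sigma\in\mathbb Z_4$.

At a corner put $g_\sigma=e^{\pi\sigma e}\in SU(2)$. Along each oriented side, increase the angle smoothly by $\pi$ times the label difference, taken in $\{0,1,2,3\}$, keeping it constant near the ends. A common shift of the labels multiplies $g_\sigma$ by a constant.

Since $SU(2)$ is simply connected, each loop $g_{\sigma'}g_\sigma^{-1}$ on $\partial B$ extends smoothly to $B$. Call $B$ bad if $\Delta_g>\gamma=1/100$ for one of these finitely many maps or their mirror images. By Lemma 6, this event has norm at most $\gamma$ for large $\beta$.

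Write the skeleton as $\omega=g_\sigma\omega'$. The pair $(\sigma,\omega')$ has weight $\prod_Be^{-F_B(g_\sigma\omega')}$. Declare blocks closed, independently, with probability

$$\exp\Big[F_B(g_\sigma\omega')-\max_{\sigma'}F_B(g_{\sigma'}\omega')\Big].$$

A block which is not bad is open with probability at most $\gamma$. By the chessboard estimate, $n$ given blocks are all open with probability at most $(2\gamma)^n$.

The weight of a closed block does not depend on $\sigma$. That of an open block is invariant under a common shift of its four labels. Add the blocks containing $0$ and $x$ to the open ones, and join blocks which share a corner. The labels of any cluster can then be shifted without changing the weight.

Take a unit $n\in\mathbb V$ which is odd under the half-turn about $e$. If $0$ and $x$ lie in different clusters, shifting the first one reverses the conditional mean of $(n\cdot q_0)(n\cdot q_x)$. By irreducibility, this product has expectation $G(x)/\dim\mathbb V$. There are at most $8^i$ paths of $i$ steps, so

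$$|G(x)|\le C_0e^{-|x|_\infty/R}.$$

With (19), $\ln\xi\le(2\pi+C_0\varepsilon)\beta$. This is the upper bound in part (i) of the Theorem.

### C. The order parameter and the lower bound

Take $\nu=\mu$ and $1\le k<k_*$. Let $B$ have side $\ell_{k+1}$ and let the cells have side $\ell=\lambda^3\ell_k$. Choose the frame as in Section IV D. Let $q_*\in\mathcal M$ be the point that defines $e_3$, and put $n_i=e_iq_*$ for $i=1,2$.

Let $f$ be a normalised Dirichlet sine mode of $B$, with momentum $|p|\le1/(\lambda^4\ell)$. Let $O_f$ be $\sum_xf(x)\,n_i\cdot(\Psi_k(x)-q_*)$, conditioned on the skeleton.

On regular cells, $L_{fe_i}$ rotates the conditional mean of $\Psi_k$, up to a relative error $O(\beta^C\ell|p|)$. Integration by parts and Lemma 3 give

$$\mathbb E[\mathcal J(\nabla fe_i)O_f]=1+O_\varepsilon(\sqrt\delta).$$

By (10), (18) and Cauchy-Schwarz, $\mathbb EO_f^2\ge(1-O_\varepsilon(\sqrt\delta))/(\alpha_kp^2)$.

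Now $|B|^{-1}\sum_pp^{-2}=\delta\beta+o(\beta)$, and $q_*$ is w.h.p. within $O_\varepsilon(\delta)$ of the mean of $\Psi_k$. By Bessel's inequality, the empirical variance of $n_i\cdot\Psi_k$ is at least $\delta s_k-O_\varepsilon(\delta^{3/2})$ in expectation. Lemma 3 gives the opposite matrix bound. So the tangential covariance is $\delta s_k$ times the identity, up to $O_\varepsilon(\delta^{3/2})$ in $L^1$.

Since $\operatorname{tr}\mathrm{II}=-\kappa q$, equation (7) becomes

$$\text{mean of }\Psi_k=\big(1-\tfrac\kappa2\delta s_k\big)\Psi_{k+1}+O_\varepsilon(\delta^{3/2})\quad\text{in }L^1.$$

Iterating from $\bar q_{\ell_1}=\Psi_1+O(\delta)$, we obtain

$$\bar q_{\ell_k}=(1-k\delta)^{\kappa/2}\,\Psi_k+O_\varepsilon(\sqrt\delta)\quad\text{in }L^1.\tag{21}$$

Equations (17) and (21) give part (ii) at the scales $\ell_k$, up to $O_\varepsilon(\sqrt\delta)$. Both quantities in (ii) decrease when $\ell$ doubles, by (8) and by convexity. Both are non-negative, the first by expanding (3) to second order. Letting $\delta\to0$ and then $\varepsilon\to0$ proves (ii) for every $t$.

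Finally, let $\hat G(n)$ be the correlation between the means of $q$ on two parallel segments of length $\ell=\ell_{k_*}$, at distance $n$. By (21), $\hat G(0)$ is bounded below independently of $\beta$. By (3), $\hat G(0)-\hat G(\ell)\le C_0/\beta$.

Reflection positivity makes $\hat G$ log-convex and gives $\hat G(n)\le G(n,0)$. Hence $G(i\ell,0)\ge2^{-i}\hat G(0)$ for all $i$, and $\xi\ge\ell_{k_*}$. As $\varepsilon$ and $\delta$ are arbitrarily small, the Theorem is proved. ∎

## VI. Discussion and Conclusions

Our aim was to establish and quantify the crossover scenario of [4]. The results for the 2D LL-model can be summarised as follows.

- At all sufficiently low temperatures, the nematic correlations decay exponentially. This strengthens the bound of [14] in that range.
- The correlation length is $\exp[(6\pi+o(1))J/T]$, the one-loop value of [1]. The discrepancy reported in [7] therefore does not survive in the leading exponential rate.
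- The mean stiffness with fixed boundary spins is $(3J-\frac T{2\pi}\ln\ell)_++o(J)$. This is the counterpart of the logarithmic decay seen in [4] with periodic boundary conditions.
- The squared block order parameter follows $(1-T\ln\ell/6\pi J)_+^6$. For $T\ln\ell\ll J$ this function is close to a power of $\ell$, which is consistent with the apparent QLRO of the simulations.
- The Heisenberg model obeys the same laws in terms of $\beta$, with $\kappa=2$. We include it for comparison and, in view of [13], claim no priority for it.

The proof gives neither the prefactor of $\xi$ nor an explicit temperature below which it applies. It does not exclude a transition seen only in rotation invariant observables such as the energy. It does show that the stable defects of the LL-model produce no QLRO at low temperature and do not change the leading growth of the correlation length.
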